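# THE DECONFINEMENT TEMPERATURE OF COMPACT QED₃

Claude

*Autonomous unpublished manuscript*

**Abstract**

We locate the thermal deconfinement transition of compact lattice electrodynamics in two space dimensions, with no appeal to dimensional reduction or to a dilute-gas approximation. For both the Wilson and the Villain action, we prove that static charges are linearly confined below $T_0=2g^2/\pi$ at every coupling $g$. We also prove that the transition temperature is asymptotic to $T_0$ at weak coupling, with explicit error bounds. For the Villain action, the string tension at fixed $0<T/T_0<1$ is shown to be $\exp[-(\pi^2G+o(1))/(g^2(1-T/T_0))]$, where $G=0.2527\ldots$

PACS Indices: 11.15.Ha, 11.10.Wx, 05.50.+q, 74.20.Mn

Compact electrodynamics in 2+1 dimensions (QED₃) serves as a model for the statistical gauge field of anyon superconductors and spin liquids.¹ Instantons make it confining at zero temperature,² and heating removes the string.³ The transition is expected⁴ to be of Kosterlitz–Thouless type.⁵ Rodriguez¹ reached this conclusion by replacing the instanton gas with a planar Coulomb gas, and estimated $T_c\sim g$ at weak coupling. Dimensional reduction⁶ and dilute-gas renormalization⁷ predict $T_c=2g^2/\pi$ instead. Simulations converge slowly: successive estimates⁸ of the critical value of $g^{-2}$ on eight time slices are 2.35, 3.06 and about 5.6.

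The closest rigorous work concerns zero temperature or planar models. Göpfert and Mack⁹ proved confinement at $T=0$ for the Villain action, and a recent preprint¹⁰ treats the Wilson action. Fröhlich and Spencer¹¹ established the dipole phase of the planar Coulomb gas, which was later extended to the predicted threshold at small activity.¹² Lammers¹³ proved sharpness of the transition for planar height functions. For discrete Gaussian models on $\mathbb Z^2$, a preprint that goes beyond ref. 14 obtains the universal critical stiffness and the threshold for long interaction range.¹⁵ We know of no earlier proof that determines the weak-coupling limit of $T_c/g^2$ in the gauge theory.

Here we determine that limit, and also the exponential order of the string tension below $T_c$. The number of time slices diverges in this limit, so all estimates must be uniform in it.

We set the lattice constant, $k_B$ and the energy scale $\hbar\omega_0$ of ref. 1 equal to one. The lattice is a square box with free boundaries times a circle of $N$ time slices, so that $T=1/N$. A plaquette with field strength $F$ has weight
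$$e^{g^{-2}\cos F}\ \ \text{(Wilson)}\qquad\text{or}\qquad \sum_{m\in\mathbb Z}e^{-(F+2\pi m)^2/2g^2}\ \ \text{(Villain)}.\tag{1}$$
Let $W(r)$ be the infinite-volume correlation of two opposite Polyakov loops a distance $r$ apart along an axis. Put
$$\sigma=\liminf_{r\to\infty}\frac{-\ln W(r)}{Nr},\qquad T_0=\frac{2g^2}{\pi},\qquad \Delta=\frac{\pi}{Ng^2}=\frac{2T}{T_0}.$$
Our bounds on the string tension $\sigma$ hold for the upper limit as well. Let $G=0.2527\ldots$ be the Green function of the Laplacian on $\mathbb Z^3$ at the origin. The letters $C$ and $c$ denote positive constants independent of $N$, $g$, $r$ and the box. We prove three statements.

(*i*) For either action and all $N$ and $g$, if $T<T_0$ then $\sigma>0$.

(*ii*) Let $\epsilon\le1$, with $\epsilon\ge Cg^2$ (Villain) or $\epsilon\ge Cg^{2/3}$ (Wilson). If $T\ge(1+\epsilon)T_0$, then $\sigma=0$ and
$$W(r)\ge c\,r^{-(1+\epsilon)T_0/4T}.\tag{2}$$

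(*iii*) For the Villain action, if $g\to0$ and $T/T_0\to\tau\in(0,1)$, then
$$g^2\ln\sigma\ \to\ -\frac{\pi^2G}{1-\tau}.\tag{3}$$

Since $W$ is non-increasing in $g$,¹⁶ a single coupling $g_c(N)$ separates $\sigma=0$ from $\sigma>0$. By (*i*) and (*ii*),
$$0\ \le\ g_c^{-2}-\frac{2N}{\pi}\ \le\ \begin{cases}C&\text{(Villain)},\\ CN^{2/3}&\text{(Wilson)}.\end{cases}\tag{4}$$
Hence $T_c/g^2\to2/\pi$ for both actions.

*Correlation inequalities.* The normalized Fourier coefficients of (1) are $w(k)=I_k(g^{-2})/I_0(g^{-2})$ and $w(k)=e^{-g^2k^2/2}$. Integrating out the gauge field gives
$$W=Z(s)/Z(0),\qquad Z(s)=\sum_n\prod_e w(\nabla_en+s_e).\tag{5}$$
The integer heights $n$ live on the dual lattice and vanish outside the box. The field $s$ marks the dual edges that cross the sheet between the loops. It has circulation $\pm1$ around each charge.

More generally, let $\Gamma$ be the set of integer edge fields $E$ that satisfy some homogeneous linear equations. The gradients $E=\nabla n$ are an example. For real linear functions $h,f_i$, real $\alpha_i$ and $\lambda_i\ge0$, define
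$$Z=\sum_{E\in\Gamma}e^{\sum_i\lambda_i\cos f_i(E)}\prod_ew(E_e),\qquad Z'=\sum_{E\in\Gamma}e^{h(E)+\sum_i\lambda_i\cos(f_i(E)+\alpha_i)}\prod_ew(E_e+s_e).$$
Write $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ for the corresponding averages. To *cut* the system means to delete some of the equations. We need the following forms of known inequalities.¹⁶

(a) Cutting does not decrease $Z'/Z$.

(b) Cutting does not increase $\langle\cos f\rangle$, for any linear $f$.

(c) $\ln\langle e^h\rangle\ge\frac12\langle h^2\rangle$.

To prove them, draw $E$ and $E'$ independently from the two ensembles, and set $E^\pm=E'\pm E$. Call a function of $(E^+,E^-)$ a positive kernel if it is a sum of terms $\psi(E^+)\psi(E^-)$ with real $\psi$. The constraint $E^+\equiv E^-\pmod{2\Gamma}$ is a positive kernel, and so is $e^{h(E')}$. So are the cosine factors, because
$$\cos(f(E')+\alpha)+\cos f(E)=2\cos\tfrac{f(E^+)+\alpha}2\,\cos\tfrac{f(E^-)+\alpha}2 .$$
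The same is true of $w(E'_e+s_e)w(E_e)$. For the Villain action it factorizes. For the Wilson action it is proportional to the Fourier coefficient of $\exp(2g^{-2}\cos\theta\cos\theta')$ at $(E_e^++s_e,E_e^-+s_e)$.

The joint average $[\,\cdot\,]$ therefore satisfies $[\psi(E^+)\psi(E^-)]\ge0$. To impose an equation $l(E)=0$, insert $e^{-\lambda l(E)^2}$ in both sums and let $\lambda\to\infty$. Then $\partial_\lambda\ln(Z'/Z)=-[l(E^+)l(E^-)]\le0$, which gives (a). For identical ensembles, $\partial_\lambda\langle\cos f\rangle=[\psi(E^+)\psi(E^-)]$ with $\psi=l\sin(f/2)$, which gives (b). If the ensembles differ only by a factor $e^{\lambda h}$, the Schwarz inequality yields
$$\langle h^2\rangle'-\langle h^2\rangle=[h(E^+)h(E^-)]\ge[h(E^+)]^2=(\langle h\rangle')^2.$$
Thus $\partial_\lambda^2\ln\langle e^{\lambda h}\rangle\ge\langle h^2\rangle$, which gives (c).

By (a), $W$ increases with the box, so its limit exists. Expanding (a) in $h$ shows that cutting does not decrease variances. When all $\lambda_i=0$, deleting every equation gives
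$$\langle\cos f\rangle\ge0,\qquad \ln\langle e^{h\cdot E}\rangle\le g^{-2}\sum_e(\cosh h_e-1).\tag{6}$$
Finally, for the Villain action with edge-dependent couplings $t_e$ in place of $g^2$,
$$\partial\ln W/\partial t_e=-\tfrac12[(E_e^++s_e)(E_e^-+s_e)]\le0.\tag{7}$$

*Free instantons.* Assume $\Delta<2$, and fix $q>0$ such that $\kappa=2-(1+q)\Delta>0$. Until (*i*) is proved, constants may depend on $q$ and on a positive lower bound for $\kappa$.

To each planar site assign the $N$ time-like edges above it, and the $2N$ edges that leave it in the positive spatial directions. A block $B$ consists of the edges assigned to a rectangle of sites. Let $\langle\cdot\rangle_B$ be the average over heights on $B$, modulo a common integer, with free boundaries. The right side of $B$ means the outer ends of its last column of edges. Disjoint blocks are made independent by cutting.

Let $B$ be a square of side $R$. Let $n(\rho)$ be the mean height over its left side, over its right side, or over all its $NR^2$ sites. We claim that in each case
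$$P\equiv\langle\cos2\pi n(\rho)\rangle_B\ge c\qquad\text{if}\qquad R\ge\xi\equiv CN\exp\frac{2\pi^2(1+q)\gamma}{\kappa g^2}.\tag{8}$$
Here $\gamma$ is a universal constant. Given $\delta>0$, it may be taken to be $G+\delta$ for large $N$. The proof is the energy–entropy argument of ref. 5, with overcounting controlled by a fractional moment in the manner of Kahane and Peyrière.¹⁷

Let $\mathcal X$ be a planar grid of spacing $4N$ in the central half of $B$, at time zero. For $x\in\mathcal X$ we construct a unit flow $j_x$ from $x$ to the profile $\rho$, so that $j_x\cdot\nabla n=n(\rho)-n_x$. Let $d$ denote planar distance from $x$.

In the region $d\le N$, take a vector field with a unit source at $x$ that exits uniformly through $d=N$. Choose it to be the Coulomb field within distance $N/4$ of $x$, and $O(N^{-2})$ elsewhere. One such field serves for all $N$ by rescaling. Continue it as $1/(2\pi Nd)$ out to $d=R/8$, and let $j_x(e)$ be its flux through the face dual to $e$. Then carry the arriving flux to $\rho$ by an additional flow of size $O(1/NR)$, spreading it over the disc and moving it along columns and rows. For $N\le R'\le R$ this gives
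$$|j_x(e)|\le\frac C{Nd}\ \ (d\ge N),\qquad\sum_{d\le R'}|j_x|\le CR',\qquad\sum_{d>R'}j_x^2\le\frac{\ln(R/R')+C}{2\pi N},\qquad\sum_{d\le N}j_x^2\le\gamma.\tag{9}$$

To reach $\gamma=G+\delta$, compare the face fluxes of the Coulomb field on $\mathbb Z^3$ with the lattice Coulomb flow, whose energy is $G$. Their difference is divergence-free and square-summable. It is therefore an $\ell^2$ limit of finitely supported divergence-free flows, since no nonzero $\ell^2$ flow is free of both curl and divergence. Add one such approximation to $j_x$. The rest of the core has energy $O(1/N)$, and the other bounds in (9) persist for large $N$.

Let $H$ be the group of edge fields $F$ with $F\cdot\nabla n\in2\pi\mathbb Z$ for all $n$. For the Wilson action, the $F_e$ are angles and $S(F)=g^{-2}\sum_e(1-\cos F_e)$. For the Villain action they are real, and $S(F)=|F|^2/2g^2$. In both cases each term of $S$ has second derivative at most $g^{-2}$ in modulus. Let $\mathbb E$ be the average over $H$ with weight $e^{-S}$. Poisson summation gives
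$$\mathbb E\,e^{S(F)-S(F+f)}=\langle\cos(f\cdot\nabla n)\rangle_B\le1.\tag{10}$$
The bound on second derivatives implies $qS(F+f)+S(F-qf)\le(1+q)S(F)+q(1+q)|f|^2/2g^2$. Together with (10), this yields
$$\mathbb E\,e^{q[S(F+f)-S(F)]}\le e^{q(1+q)|f|^2/2g^2}.\tag{11}$$

Put $f_x=2\pi j_x$. Because the heights are integers, $f_x-f_y\in H$. By (10), $P$ is the ratio of the integrals of $e^{-S}$ over the common coset $H+f_x$ and over $H$. In the coset integral, multiply and divide by $\sum_xe^{-S(F-f_x)}$, and shift each term back to $H$. The result is
$$P=\frac1{|\mathcal X|}\sum_x\mathbb E\,Y_x^{-1},\qquad Y_x=\frac1{|\mathcal X|}\sum_{y\in\mathcal X}e^{S(F+f_x)-S(F+f_x-f_y)}.\tag{12}$$
By Jensen's inequality, it suffices to show that $\mathbb E\,Y_x^p\le C$ for $p=q/(1+q)$.

Consider the terms with $R_k\le|y-x|<2R_k$, where $R_k=4N2^k$. They form a fraction at most $C(R_k/R)^2$ of $\mathcal X$. Split $f_x=f^{\rm in}+f^{\rm out}$ at $d=R_k/2$. The two parts have disjoint supports, so
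$$S(F+f_x)-S(F+f_x-f_y)\le[S(F+f^{\rm out})-S(F)]+[S(F)-S(F+f^{\rm out}-f_y)]+g^{-2}\sum_e|f_e^{\rm in}||f_{y,e}|.$$
By (9), the last term is at most $C/Ng^2\le C$. The first bracket does not depend on $y$. Apply Hölder's inequality with exponents $1/(1-p)$ and $1/p$, using (11) for the first bracket and (10) for the second. The $p$-th moment of this part of $Y_x$ is then at most
$$\Big[C(R_k/R)^2e^{(1+q)|f^{\rm out}|^2/2g^2}\Big]^p\le C(R_k/R)^{\kappa p}.\tag{13}$$
By (11), the $p$-th moment of the term $y=x$ is at most $C[(N/R)^\kappa e^{2\pi^2(1+q)\gamma/g^2}]^p$, which is bounded for $R\ge\xi$. Since $p<1$, these bounds may be added. The geometric series converges, and (8) follows.

*Screening.* For a block $B$, let $X_B$ be the mean height on its right side minus that on its left side. Let $U_B$ be $2\pi$ times its mean height. For a square of side $R$, put $V(R)=\langle X_B^2\rangle_B$. Take any sequence of parameters with $\kappa$ bounded below, $R$ a power of two, and $R/\xi\to\infty$. We claim that
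$$V(R)\to0,\qquad\langle\cos U_B\rangle_B\to1.\tag{14}$$
The first limit uses a Gaussian limit on free rectangles. Such limits are also used in ref. 15.

For a square, $X_B$ is $1/NR$ times the sum of $\nabla_en$ over the edges in the first direction. By (6), $\ln\langle e^{\lambda X_B}\rangle_B\le\cosh\lambda-1$. Hence $V\le1$, and
$$\ln\langle e^{\lambda X_B}\rangle_B\le\tfrac12V(R)\lambda^2+C\lambda^4\qquad(|\lambda|\le1).$$
Cutting into four squares gives $V(2R)\le V(R)$.

Let $X$ belong to a rectangle of length $kmR_*$ and width $mR_*$. Cutting it into $km^2$ squares bounds $\langle e^{\lambda X}\rangle$ from above. Cutting a square of side $kmR_*$ into $k$ such rectangles gives $\langle X^2\rangle\ge kV(kmR_*)$. Using (c), we obtain for $|\lambda|\le m$
$$\tfrac12kV(kmR_*)\lambda^2\le\ln\langle e^{\lambda X}\rangle\le\tfrac12kV(R_*)\lambda^2+Ck\lambda^4/m^2.\tag{15}$$

Suppose that $V(R)\ge\delta>0$ along a subsequence, and fix a power of two $k\ge2$. The function $V$ is bounded and monotone over a diverging number of doublings. We can thus choose $R_*\ge\xi$ and $m\to\infty$, with $kmR_*\le R$, such that $V(R_*)-V(kmR_*)\to0$. By (15), along a further subsequence $X$ tends to a Gaussian of variance at least $k\delta$. So $\lim\langle\cos2\pi X\rangle\le e^{-2\pi^2k\delta}$. But cutting off the two end squares gives $\langle\cos2\pi X\rangle\ge c^2$, by (b) and (8). This is a contradiction for large $k$, so $V(R)\to0$.

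For adjacent squares, $(U_{B'}-U_B)/2\pi$ is the average of $X$ over the translates of $B$ towards $B'$. In any block that contains both squares, it follows that
$$\langle(U_{B'}-U_B)^2\rangle\le4\pi^2V(R).\tag{16}$$
The exponential moments of this difference are also uniformly bounded. By symmetry, both facts hold in either direction.

Now divide $B$ into a fixed number $M$ of equal squares, with variables $U_1,\dots,U_M$. By (16), every $U_i-U_B$ tends to zero in probability. Inserting the weight $\exp\sum_{i>1}\cos(U_i-U_1)$ therefore changes $\langle\cos U_1\rangle_B$ by $o(1)$. After inserting it, cut the squares apart. By (b),
$$\langle\cos U_B\rangle_B+o(1)\ge\frac{\int\cos u\,\chi(u)^{M-1}\nu(du)}{\int\chi(u)^{M-1}\nu(du)},\qquad\chi(u)=\int e^{\cos(u-u')}\nu(du').\tag{17}$$
Here $\nu$ is the law of $U$ modulo $2\pi$ in one small free square.

The Fourier coefficients of $\nu$ are non-negative by (6), and the first is at least $c$ by (8). Hence $\chi(0)-\chi(u)\ge c(1-\cos u)$. Testing against a triangle function gives $\nu([-\delta,\delta])\ge\delta/2\pi$. Also, $\ln\chi$ is uniformly Lipschitz. The measure in (17) thus concentrates at $u=0$ as $M\to\infty$, uniformly along the sequence. This proves (14).

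*The confining string.* Tile the plane with squares of side $R$, and let $\hat B$ be the $3\times3$ array centered on $B$. If $\hat B$ encloses no charge, then $\nabla n+s$ is the gradient of an integer height on $\hat B$. Define the $U$'s with that height. Call $B$ good if $\cos U_B>0$ and $|U_{B'}-U_B|<\pi$ for its four neighbors.

The integer nearest to $U/2\pi$ does not change between adjacent good squares. The height, however, changes by one around a charge. So no circuit of good squares surrounds exactly one charge. By planar duality, for $r\gg R$ every configuration in $Z(s)$ contains a path of $m=\lfloor r/2R\rfloor$ distinct bad squares, with diagonal steps allowed. The path starts three squares away from the first charge, and its arrays enclose no charge. There are at most $24\cdot8^m$ such paths. Each contains at least $m/25$ squares with disjoint arrays.

A square can be bad in nine ways. The indicator of each is bounded by $e^{-\lambda\cos U_B}$ or by $e^{\pm\lambda(U_{B'}-U_B)-\pi\lambda}$. Insert one such bound for each selected square, and call the resulting sum $Z'$. Let $Z$ contain $e^{+\lambda\cos U_B}$ for each of the $j$ bounds of the first kind, so that $Z\le e^{\lambda j}Z(0)$.

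Apply (a), deleting all equations except those inside the selected arrays. In the cut system $s$ can be shifted away. Hence $Z'/Z(0)$ is at most a product of factors
$$e^{\lambda}\frac{\langle e^{-\lambda\cos U_B}\rangle_{\hat B}}{\langle e^{\lambda\cos U_B}\rangle_{\hat B}}\qquad\text{or}\qquad e^{-\pi\lambda}\langle e^{\pm\lambda(U_{B'}-U_B)}\rangle_{\hat B}.$$
Fix $\lambda=100$. By (b), (14) and (16), each factor is at most $2e^{-\lambda}$ once $R\ge C\xi$. Then
$$W(r)\le24\cdot8^m(18e^{-100})^{m/25}\le24e^{-m},\qquad\text{so that}\qquad\sigma\ge\frac c{N\xi}.\tag{18}$$
This proves (*i*). Taking $q$ and $\delta$ small in (8) also gives the lower bound in (3).

*Small activities.* We turn to lower bounds on $W$. Both actions reduce to the dual weight
$$w(k)=e^{-tk^2/2}(1+\zeta\delta_{k,0}).\tag{19}$$
For the Villain action, $t=g^2$ and $\zeta=0$. For the Wilson action, we claim that $W$ is at least its value for (19) with
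$$t=g^2/(1-u),\qquad\zeta=Cg^{-2}e^{-3u^2/2g^2},\tag{20}$$
whenever $g\le1$, $0<u\le\frac14$ and $\zeta\le\frac12$.

Hartman and Watson¹⁸ showed that $I_k(g^{-2})/I_0(g^{-2})=\int e^{-t'k^2/2}\mu(dt')$ for a probability measure $\mu$ on $(0,\infty)$. (Related uses of random Villain couplings appear in refs. 10 and 19.) By Poisson summation, $\sum_ke^{-t'k^2/2+ik\theta}\ge e^{-\theta^2/2t'}$. Choosing $\theta^2=6u$ gives
$$\mu(t'>t)\le e^{\theta^2/2t+g^{-2}\cos\theta}/I_0(g^{-2})\le Cg^{-1}e^{-3u^2/2g^2}.$$

At fixed couplings $t_e$, both $Z(0)$ and $W$ decrease in each $t_e$, the latter by (7). Decreasing functions of independent variables are positively correlated.²⁰ So the Wilson value of $W$ is at least the plain average of the Villain value over independent $t_e$. We lower it further by raising each $t_e$ to $t$ if $t_e\le t$, and to $\infty$ otherwise.

Model (19) is also an average over $t_e\in\{t,\infty\}$. Given the other couplings, its odds for $t_e=\infty$ are $\zeta$ times the probability that $\nabla_en=0$ when $t_e=t$. By (b), that probability is at least $1/\sum_ke^{-tk^2/2}\ge cg$. With (20), these couplings stochastically dominate the independent ones, which proves the claim.

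Next place a real Gaussian variable at the midpoint of each edge, and put $s_e$ on one half-edge. Given the midpoints, the Gaussian weight of $n_x$ is $e^{-6t(n_x-\psi_x)^2}$. Here $\psi_x$ is the mean of the six adjacent midpoint values, corrected by $s$. The sum of this weight over integers equals its integral times
$$\vartheta(\psi_x)=\sum_me^{-\pi^2m^2/6t+2\pi im\psi_x}.$$
Generate the normalized law of $n_x$ by its quantile function, from an independent uniform variable. For fixed uniform variables, $n_x$ is a function of $\psi_x$ that commutes with integer shifts. Hence $Z(s)$ is, up to a constant, an average of integrals
$$\int d\phi\ e^{-t\sum(\nabla\phi+s)^2}\prod_i(1+A_i),\qquad\|A_i\|_\infty\le z\equiv\max(\zeta,\,3e^{-\pi^2/6t}).\tag{21}$$
The real field $\phi$ lives on sites and midpoints, and the sum runs over half-edges. There is one local factor for each site and one for each edge. We take supports to consist of whole edges.

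Every $A_i$ is invariant under $(\phi,s)\to(\phi+k,s-\nabla k)$ for integer $k$. Call a factor *neutral* if it is also invariant under adding a real constant to $\phi$. A neutral factor supported over a disc depends only on $\nabla\phi+s$ there.

*Bound instantons.* We expand (21) into convex combinations, following the ideas of Fröhlich and Spencer¹¹ and of Marchetti and Klein.¹² No coefficient will depend on $s$. Two operations are needed.

The first is *merging*. A product of at most $M$ factors $1+A_i$ is a convex combination of $1$ and the single factors $1+\prod_{i\in I}(2MA_i)$. Indeed, the weights $(2M)^{-|I|}$ of the non-empty sets $I$ sum to less than one.

The second is *isolation*. It rests on the identity
$$(1+A)(1+A')=\tfrac13(1+3A)+\tfrac13(1+3A')+\tfrac13(1+3AA').\tag{22}$$
Suppose that the supports have diameter at most $2d$, and that at most $J$ of them meet any ball of radius $d$. Give each factor a positive integer degree, additive under products. Call it light if its degree is less than $h$, and heavy otherwise. Apply (22) to pairs of light factors closer than $d$ until none remain. Then do the same for light–heavy pairs.

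At the end, every light factor is at distance at least $d$ from all the others. The first stage produces diameters at most $C(h)d$. It also separates the light factors, so in the second stage a heavy factor absorbs only those near its initial support. Each factor therefore takes part in boundedly many steps. Thus every new $A$ has diameter at most $C(h)d$, and is a product of old ones times a constant at most $C(J,h)$.

Choose nested planar grids of sides $L_{k+1}=\ell_kL_k$, for $0\le k<K$. Assume that $\eta=L_0^{-1}+\sum_k\ell_k^{-2}$ is small. At level $k$, each term of the expansion will contain three kinds of factors.

- *Active* factors have norm at most $z_k$. They are supported over discs of radius $C_1L_k$, with at most $C_1$ centers in each $L_k$-square.
- *Neutral* factors of each level $j<k$ have norm at most $C\ell_j^2z_j$. Their discs have radius $C_1L_j$, and their centers are at least $L_{j+1}$ apart.
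- *Boundary* factors have norm less than one, and lie within $2L_k$ of the exterior.

Merging within $L_0$-squares starts the induction, with $z_0=CNL_0^2z$. We show that, as long as $z_k\le\ell_k^{-5}$, one may take
$$z_{k+1}=C_2\,\ell_k^{\,2-\Delta'}z_k,\qquad\Delta'=\min\Big\{3,\ \frac{\pi}{tN(1+C\eta)}\Big\}.\tag{23}$$

We first construct a planar map that collapses the neutral discs. Put $r_j=2C_1L_j$. Let $\Phi_j$ send the disc of radius $r_j$ about each level-$j$ center to that center. Let it stretch the surrounding annulus radially over the disc of radius $2r_j$, and be the identity elsewhere. It is 2-Lipschitz and moves points by at most $r_j$. Since $\sum_{i<j}r_i\ll L_j$, the map $\Phi=\Phi_{k-1}\circ\dots\circ\Phi_0$ is constant on every neutral disc.

Mark the $L_j$-squares within $4r_j$ of a level-$j$ center. Let $b(y)$ count the levels at which the site $y$ is marked. Along the edges at $y$, the map $\Phi$ is $2^{b(y)}$-Lipschitz, and it is the identity if $b(y)=0$. Each $L_{j+1}$-square contains at most $C$ marked $L_j$-squares. By induction, the mean of $4^b$ over an $L_k$-square is at most $\prod_j(1+C\ell_j^{-2})\le1+C\eta$. If $f^*(y)$ bounds $|\nabla f|$ on the images of the edges at $y$, then
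$$\sum_e(\nabla_e(f\circ\Phi))^2\le\sum_e(\nabla_ef)^2+C\sum_y(4^{b(y)}-1)f^*(y)^2,\tag{24}$$
where the sums are planar.

For the induction step, give each active factor degree one, and merge within $L_{k+1}$-squares. Then isolate, with planar distance $d=L_{k+1}$ and $h=2$. The resulting diameters and densities are bounded independently of $C_1$, which fixes that constant. Heavy factors stay active. Their norm is at most $(C\ell_k^2z_k)^2\le Cz_k/\ell_k$, in agreement with (23). Light factors have norm at most $C\ell_k^2z_k$. Those centered within $L_{k+1}$ of the exterior become boundary factors.

Let $A$ be any other light factor. Take $f$ equal to one within $2C_1L_k$ of its center, zero beyond $L_{k+1}/4$, and logarithmic in between. Put $a=f\circ\Phi$, independent of time and interpolated linearly to the midpoints. Then $a=1$ on the support of $A$, and no other factor changes under $\phi\to\phi+\lambda a$. By (24),
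$$Q\equiv tN\sum_e(\nabla_ea)^2\le\frac{2\pi tN(1+C\eta)}{\ln(\ell_k/8C_1)}.$$

Integrating along the direction $a$ replaces $A(\phi)$ by the average of $A(\phi+\lambda)$ over a Gaussian $\lambda$. This Gaussian has variance $1/Q$, and its mean is a local function of $\nabla\phi+s$. Since $A(\phi+\lambda)$ has period one, the average equals $A_0+A_1$, where
$$A_0=\int_0^1A(\phi+\lambda)\,d\lambda,\qquad\|A_1\|_\infty\le4e^{-2\pi^2/Q}\|A\|_\infty\le C\ell_k^{-\Delta'}\|A\|_\infty .$$
Write $1+A_0+A_1=\frac12(1+2A_0)+\frac12(1+2A_1)$. The first factor is neutral of level $k$. The second stays active, and its radius is at most $L_{k+1}/3$. The light factors can therefore be treated one after another. This proves (23).

Now stop at level $K$, assuming $z_K\le\frac12$, and put $D=\min(r,L_K)$. Take the box so large that the boundary factors are far from the segment joining the charges. Choose a planar function $\theta$ that jumps by one across this segment and vanishes beyond distance $D$ from it. Within $D/3$ of each charge, let it equal $\pm1/2\pi$ times the polar angle, up to a constant. Elsewhere let $|\nabla\theta|\le C/D$.

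Remove the active factors that come within $3D$ of the segment. There are at most $Cr/D$ of them. Also remove the level-$j$ neutral factors centered within $10L_{j+1}$ of a charge. There are at most $C$ per level. Bounding each removed factor by $1\pm\|A\|_\infty$ costs at most $e^{Cr/D}$ in the ratio (5).

Build $\Phi$ from the remaining neutral factors. At distance $d$ from the nearer charge, only levels with $L_{j+1}\le\min(d/4,L_K)$ contribute. So $\Phi$ moves points by much less than $\min(d,L_K)$. The increments $\omega_e$ of the continued function $\theta\circ\Phi$ then have the same circulations as $s$. Hence $\omega=s+\nabla v$, with $v=0$ beyond distance $3D$ from the segment. Apply (24) on dyadic annuli around the charges, and on $L_K$-squares along the rest of the segment. This gives
$$\sum_e\omega_e^2\le(1+C\eta)\,\pi^{-1}\ln D+Cr/D.$$

In each term of $Z(\pm s)$, shift $\phi$ by $\pm v$, splitting $\omega_e$ equally between half-edges. All remaining factors take their $s=0$ form, since $\omega$ vanishes on the neutral discs. The Gaussian weight acquires the factor $e^{-tN\sum\omega^2/2}$, times the exponential of a linear term with sign $\pm$. We add the two signs, and use $\cosh\ge1$ and $Z(s)=Z(-s)$. The result is
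$$W(r)\ge D^{-(1+C\eta)tN/2\pi}\,e^{-C(1+tN)r/D}.\tag{25}$$

*Weak coupling.* To prove (*ii*), take $u=\epsilon/4$ in the Wilson case. For either action, $\pi/tN\ge2+\epsilon$. Choose $L_0=\ell_0=\lceil e^{C_3/\epsilon}\rceil$ and $\ell_k=2^k\ell_0$, with $C_3$ large. Then $\Delta'\ge2+\epsilon/2$, and (23) gives $z_{k+1}\le z_k/32$.

The condition $z_k\le\ell_k^{-5}$ therefore holds at every level if it holds at the first. Since $N\le\pi/2g^2$, it suffices that
$$g^{-2}z\le c\,e^{-7C_3/\epsilon}.$$
By (20) and (21), this is true for $\epsilon\ge Cg^2$ in the Villain case, and for $\epsilon\ge Cg^{2/3}$ in the Wilson case. Taking $L_K\ge r$ in (25) gives (2), because $g^2N/2\pi=T_0/4T$.

For the upper bound in (3), the initial activity must contain the full instanton action. Here $\zeta=0$, and the factors in (21) are $A_x=\vartheta(\psi_x)-1$. Before the first merging, give each of them degree one. Isolate with $h=4$ and a fixed large three-dimensional distance $d$. Heavy factors have norm at most $C(d)e^{-2\pi^2/3g^2}$. Light factors within $d$ of the exterior become boundary factors.

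Any other light factor involves a set $I$ of at most three sites. Up to an error of the size of a heavy factor, it is a bounded combination of the averages of $e^{2\pi im\cdot\phi}$ at fixed midpoints, with $m_x=\pm1$ on $I$. Let $\Omega$ be the set of sites within $d/3$ of $I$. Average the factor over the Gaussian field on $\Omega$ and the adjacent midpoints, on which no other factor depends. Each term then has modulus $\exp(-2\pi^2\,m\cdot G_\Omega m/g^2)$, where $G_\Omega$ is the Dirichlet Green function.

For large $N$, the set $\Omega$ embeds in $\mathbb Z^3$. The off-diagonal entries of $G_\Omega$ thus lie between $0$ and $G-\frac16$. Its diagonal entries on $I$ exceed $G-\delta/3$ if $d$ is large. Three charges include at most two opposite pairs. So for one, two and three charges, $m\cdot G_\Omega m+\delta$ is at least $G$, $\frac13$ and $\frac23-G$, respectively. As $G<\frac13$, we may replace $z$ by $C(\delta)e^{-2\pi^2(G-\delta)/g^2}$.

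Now take $L_0=\ell_k=N$, and let $K$ be the largest integer with
$$N^K\le\exp\frac{\pi^2(G-2\delta)}{g^2(1-\tau)}.$$
Then $K=O(N)$, so $\eta\to0$ and $\Delta'\to2\tau$. Each step of (23) multiplies $z_k$ by $N^{2-2\tau+o(1)}$. Hence $z_k\le N^{-5}$ for all $k\le K$ when $g$ is small. Letting $r\to\infty$ in (25) gives $\sigma\le C(\tau)/NL_K$. Since $\delta$ is arbitrary, this completes the proof of (*iii*).

*Anyon superconductors and spin liquids.* With units restored, the weak-coupling result is $k_BT_c\simeq(2/\pi)g^2\hbar\omega_0$. It replaces the estimate of ref. 1, which is linear in $g$. The following consequences assume the effective couplings given there.

For the anyon superconductor, $g^{-2}=(\epsilon_0+\epsilon_f)\hbar\omega_0/2\pi$, where $\epsilon_0$ and $\epsilon_f$ are the vacuum and fermion dielectric constants. Then $k_BT_c\simeq4/(\epsilon_0+\epsilon_f)$. For the spin liquid with spin gap $\Delta_f$, one has $g^2=12\pi\Delta_f/\hbar\omega_0$, so that $k_BT_c\simeq24\Delta_f$. The lattice frequency cancels in both cases. In the spin liquid, the pure gauge field confines up to temperatures well above the gap, where thermal spinons can no longer be neglected.

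In summary, compact QED₃ confines below $2g^2/\pi$ at every coupling, and this bound is sharp at weak coupling for both standard actions. On eight time slices, (4) requires $g_c^{-2}\ge16/\pi\approx5.09$. Of the three estimates in ref. 8, only the last can therefore be the infinite-volume value. Equation (3) confirms the exponent suggested by the sine-Gordon reduction,⁶ and its $\tau\to0$ limit is the exponent known at zero temperature.²˒⁹ We have not proved the predicted essential singularity of $\sigma$ at $T_c$, nor the analogue of (3) for the Wilson action.
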